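\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sps}{\Sigma\Pi\Sigma}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calV}{\mathcal{V}}

\begin{document}

\title{\sc Depth-3 Identity Testing over Small Fields\\ is Fixed-Parameter Tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a hitting set of size $f(k,q)\cdot n^3d^3$ for depth-$3$ circuits over
$\FF_q$ with top fanin $k$, degree $d$ and $n$ variables. The earlier tests of Kayal and
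Saxena (CCC 2006) and of Saxena and Seshadhri (STOC 2011) run in time $\poly(n,d^k)$.
Our result takes the top fanin out of the exponent. Over every fixed finite field it gives
a deterministic polynomial time black-box test for depth-$3$ circuits whose top fanin grows
slowly with the size.

Over an arbitrary field, we remove $k$ from the exponent for circuits in which every linear
form has a bounded number of variables.

The main tool is a theorem on sums of products of polynomials that are constant along
prescribed directions. We show that such a sum, if nonzero, is nonzero on one of
$\poly(\log d)$ translates of a fixed subspace of small dimension. The function $f$ is of
tower type, and the case of general linear forms over large fields remains open.
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) is the problem of deciding whether an arithmetic circuit
computes the zero polynomial. A random evaluation answers the question with high
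probability~\cite{Sch80,Zip79}, while a deterministic polynomial time algorithm would prove
new circuit lower bounds~\cite{KI04}. A \emph{black-box} test sees only values of the
circuit. Designing one amounts to constructing a \emph{hitting set}: a set of points such
that every nonzero polynomial of the class is nonzero at one of them. Over a small field
the points may come from an extension field. This is unavoidable, since $x^q-x$ vanishes on
all of $\FF_q$.

This paper is about circuits of depth $3$.

\begin{definition}{\bf[Depth-3 circuits]}
A $\sps(k,d,n)$ circuit over a field $\FF$ is an expression
\[
C=\sum_{i=1}^k\alpha_i\prod_{j=1}^{d_i}\ell_{i,j},\qquad \alpha_i\in\FF,\quad d_i\le d,
\]
where each $\ell_{i,j}\in\FF[x_1,\ldots,x_n]$ has degree at most $1$. The number $k$ is the
\emph{top fanin}.
\end{definition}

Dvir and Shpilka~\cite{DS06} gave a quasi-polynomial test for constant $k$. They did so by
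bounding the rank of the linear forms in a simple and minimal identity, and Karnin and
Shpilka~\cite{KS08} turned such rank bounds into hitting sets. Saxena and
Seshadhri~\cite{SS11} lowered the rank bound to $O(k^3\log d)$, which gave a black-box test
running in time $\poly(n,d^{k^3\log d})$. Better rank bounds followed~\cite{KS09,SS13}. A
different approach of Kayal and Saxena~\cite{KS07} gave a $\poly(n,d^k)$ time test that reads
the circuit. Saxena and Seshadhri~\cite{SS12} then achieved time $\poly(n)\,d^k$ in the
black-box setting over every field, and \cite{ASSS16} extended this to products of bounded
transcendence degree.

To our knowledge, the exponent $k$ has not been lowered to $o(k)$ over any field, even for
tests that read the circuit. In characteristic $0$ there are hitting sets of subexponential
size for all circuits of constant depth~\cite{LST21,AF22}, and of polynomial size for sums of
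powers of linear forms~\cite{BLM+26}. Neither result gives a polynomial time test for
$\sps(k,d,n)$ circuits with growing $k$. See \cite{KST26} for a recent account of the area.

The goal stated in \cite{SS11} is a polynomial time test for all depth-$3$ circuits. A
necessary step is a running time whose exponent does not depend on $k$. We take this step over
finite fields.

\begin{theorem}[Main Theorem]\label{thm-main}
There is a computable function $f$ with the following property. For every prime power $q$, the
$\sps(k,d,n)$ circuits over $\FF_q$ have a hitting set of size at most
\[
f(k,q)\cdot n^3d^3,
\]
which can be constructed deterministically in time $f(k,q)\cdot\poly(n,d)$. Its points lie over
an extension of $\FF_q$ with at most $f(k,q)\cdot\poly(n,d)$ elements.
\end{theorem}

Nothing is assumed about the circuit. It need not be simple, minimal or multilinear, and its
linear forms may be dense and may repeat.

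Why do the earlier methods stop at $d^k$? They reduce the number of variables and then
evaluate on a full grid. The reduction of \cite{SS12} leaves $k$ variables, so the grid has
about $d^k$ points. One might hope that a small field makes the problem finite, since there are
only $q^r$ linear forms in $r$ variables. But over $\FF_2$ there are simple and minimal
identities of rank $\Omega(k\log d)$ \cite{SS11}, so rank bounds do not give this.

We also reduce to $k$ variables, but we avoid the grid. We arrange that the linear forms of the
reduced circuit point in few \emph{directions}, although they remain distinct. We then prove
that a nonzero circuit of this kind is nonzero on one of a small number of parallel lines.

\subsection{Consequences}

Let $\tow(0)=1$ and $\tow(h+1)=2^{\tow(h)}$. Our proof gives $f(k,q)\le\tow(O(q^k))$. This is
enormous, but it is enough to go past constant top fanin.

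\begin{corollary}\label{cor-poly}
Fix a finite field $\FF_q$. There is a deterministic polynomial time black-box identity test for
depth-$3$ circuits over $\FF_q$ of size $S$ and top fanin at most $\log_q\log^*S-O(1)$.
\end{corollary}

The method also works over every field when the linear forms are sparse. Their coefficients are
then unrestricted, and the bottom fanin replaces the top fanin in the exponent.

\begin{theorem}\label{thm-sparse}
There is a computable function $f'$ with the following property. Over any field, the
$\sps(k,d,n)$ circuits in which every $\ell_{i,j}$ involves at most $c$ variables have an
explicit hitting set of size at most $f'(k,c)\cdot n^2d^{\,c+3}$.
\end{theorem}

These results fall short of the goal of \cite{SS11} in two ways. The dependence on $k$ is far
from polynomial. And over large fields, including $\QQ$, we prove nothing new for circuits with
dense linear forms.

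Several ingredients have earlier sources. Removing unknown functions from an equation one at a
time, by moving along their level sets, is Abel's method for functional equations~\cite{Abe23}.
We use it with Casorati determinants, the analogue of Wronskians for translations. Products of
functions that each ignore one direction are familiar from multiparty communication
complexity~\cite{BNS92}. The factor $\log d$ comes from a doubling argument, in the spirit of
\cite{DS06,SS11}. Our Lemma~\ref{lem-cert} is essentially the variable reduction of \cite{SS12},
which builds on \cite{KS07}. We need it for a different family of substitutions, so we include a
proof, based on the relation between valuations and flags of subspaces~\cite{BG84,AK06}. The new
ingredients are Theorem~\ref{thm-cyl} and the use of a substitution that leaves few directions.

\subsection{Organization}

Section~\ref{sec-example} gives an example showing that a logarithmic number of translations is
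needed. Section~\ref{sec-hit} contains the proofs. After fixing notation in
Section~\ref{subsec-prelim}, we describe the argument informally in
Section~\ref{subsec-intuition}. Sections~\ref{subsec-span} and~\ref{subsec-elim} treat
polynomials with few directions, and Section~\ref{subsec-reduce} treats the reduction of
variables. The hitting set is assembled in Section~\ref{subsec-count}.
Theorems~\ref{thm-main} and~\ref{thm-sparse} are deduced in Sections~\ref{subsec-main}
and~\ref{subsec-sparse}.

\section{Circuits That Vanish on Many Lines}\label{sec-example}

Our test restricts a polynomial to translates of a line. In positive characteristic, no bounded
set of translates will do, even with two variables and two terms.

\begin{lemma}\label{lem-example}
Let $\KK$ be a field of characteristic $p$ and let $\omega\in\KK^*$. Let $Z\subset\KK^2$ be a
finite set with $p^{|Z|}\le d$. Then there is a nonzero polynomial $g_2(u_2)-g_1(u_1)$ of degree
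at most $d$ that vanishes on the line $\{(\theta,\omega\theta)+z:\theta\in\KK\}$ for every $z$ in
the additive group generated by $Z$.
\end{lemma}

\begin{proof}
Let $G\subset\KK$ be the additive group generated by the elements $z_2-\omega z_1$ with $z\in Z$.
Then $|G|\le p^{|Z|}\le d$. The polynomial $A(y)=\prod_{g\in G}(y-g)$ is nonconstant and satisfies
$A(y+g)=A(y)$ for all $g\in G$. Take the nonzero polynomial $A(u_2)-A(\omega u_1)$. At the point
$(\theta+z_1,\omega\theta+z_2)$ its two arguments differ by $z_2-\omega z_1\in G$, so it vanishes
there.
\end{proof}

Products over additive groups are also the source of the high rank identities in
\cite{KS07,SS11}. The example shows that the translations must generate a group with more than
$d$ elements. We shall see that $O(\log d)$ generators suffice, and that only sums of boundedly
many generators need to be tried.

\section{The Hitting Set}\label{sec-hit}

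\subsection{Preliminaries}\label{subsec-prelim}

We write $[n]$ for $\{1,\ldots,n\}$. A \emph{linear form} is a homogeneous polynomial of degree
$1$, and we identify it with its row vector of coefficients. Points are column vectors. We often
use the fact that a nonzero polynomial of degree at most $D$ in a given variable cannot vanish
identically for more than $D$ values of that variable.

Until the end of Section~\ref{subsec-elim}, we fix a field $\KK$, variables
$u=(u_1,\ldots,u_R)$, and the following data.
\begin{itemize}
\item Surjective linear maps $\pi_1,\ldots,\pi_N:\KK^R\to\KK^t$.
\item A finite set $\calV\subset\KK^R$ such that every $\ker\pi_j$ is spanned by vectors from
$\calV$.
\item Elements $\tau_1,\ldots,\tau_m\in\KK$ whose $2^m$ subset sums are distinct.
\end{itemize}

\begin{definition}{\bf[Cylinder terms]}
A \emph{cylinder term} over $\pi_1,\ldots,\pi_N$ is a polynomial
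\[
g_1(\pi_1u)\,g_2(\pi_2u)\cdots g_N(\pi_Nu),
\]
where each $g_j$ is a polynomial over $\KK$ in $t$ variables. For $N=0$, a cylinder term is a
constant.

{\bf[Steps and balls]} A \emph{step} is a vector $\tau_by$ with $b\in[m]$ and $y\in\calV$. The
\emph{ball} $B_\rho$ is the set of all sums of at most $\rho$ steps, with repetition allowed.
\end{definition}

Cylinder terms are closed under products and under translations $u\mapsto u+z$. The ball
$B_\rho$ has at most $(1+m|\calV|)^\rho$ elements.

\subsection{Intuition}\label{subsec-intuition}

Take a nonzero circuit over $\FF_q$ and substitute $x=\lambda+Mu$. Here $M$ is a matrix over
$\FF_q$ with $k$ columns, and the coordinates of $\lambda$ are linearly independent over $\FF_q$.
A form $\ell$ becomes $\ell\lambda+\ell Mu$. The constants $\ell\lambda$ keep different forms
apart, and for a suitable $M$ the circuit stays nonzero. But the linear parts $\ell M$ lie in
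$\FF_q^k$, so there are at most $q^k$ of them, whatever the degree. Collecting the factors with
proportional linear parts turns each gate into a cylinder term with $t=1$ and $N<q^k$.

Now let $F$ be a sum of $s$ cylinder terms, and single out the last map $\pi=\pi_N$:
\[
F=\sum_{i=1}^s g_i(\pi u)\,H_i(u).
\]
Moving along $\ker\pi$ does not change the $g_i$. So if $F$ vanishes at $s$ points $p+z_l$ with
$z_l\in\ker\pi$, we get $s$ linear equations in the numbers $g_i(\pi p)$. Suppose their
determinant $W(p)=\det(H_i(p+z_l))$ is nonzero. Then all the $g_i(\pi p)$ vanish, and $F$ vanishes
on the whole fiber of $\pi$ through $p$. If $p$ is a generic point of a line on which $\pi$ is
nonconstant, this forces $F=0$.

It remains to find a translate of the line on which $W$ is nonzero. The determinant $W$ is a sum
of $s!$ cylinder terms that no longer use $\pi_N$, so this is the same problem with one map
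fewer. The number of terms grows quickly along the induction, but it never depends on $d$.

There is one difficulty. The vectors $z_l$ must make $W$ a nonzero polynomial, and they must come
from a set fixed in advance. Trying $d$ values at each level would put $k$ back in the exponent.
The next subsection shows that a bounded number of steps always suffices, out of $O(\log d)$
available ones. This costs $(\log d)^\rho$ for a constant $\rho$, which is at most a constant
times $d$.

\subsection{Spanning by Few Translates}\label{subsec-span}

Fix one of the maps $\pi_j$. Let $K$ be its kernel, and let $y_1,\ldots,y_h\in\calV$ be a basis of
$K$. We write $\zeta=\xi_1y_1+\cdots+\xi_hy_h$, where the $\xi_l$ are new variables.

\begin{lemma}\label{lem-span}
Let $H=(H_1,\ldots,H_s)$ be a nonzero vector of polynomials in $\KK[u]$, each of degree less than
$2^m$. Then $H(u+\zeta)$ is a linear combination, over the field $\KK(u,\xi)$, of the vectors
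$H(u+z)$ with $z\in B_{s-1}\cap K$.
\end{lemma}

\begin{proof}
Call the steps $\tau_by_l$, for $b\in[m]$ and $l\in[h]$, the \emph{$K$-steps}. Let
$S_i\subseteq\KK(u)^s$ be the span over $\KK(u)$ of the vectors $H(u+z)$, where $z$ ranges over
sums of at most $i$ $K$-steps. Then $S_0\subseteq S_1\subseteq\cdots$ and $\dim S_0=1$. Hence
$S_i=S_{i+1}$ for some $i\le s-1$.

Let $g$ be a $K$-step. The substitution $u\mapsto u+g$ sends a vector $\sum_zc_z(u)H(u+z)$ of
$S_i$ to $\sum_zc_z(u+g)H(u+g+z)$, which lies in $S_{i+1}=S_i$. Applying this repeatedly to
$H(u)$, we see that $S_i$ contains $H(u+z)$ for \emph{every} sum $z$ of $K$-steps.

Let $c\in\KK(u)^s$ be orthogonal to $S_i$, and consider
\[
P(\xi)=c\cdot H(u+\xi_1y_1+\cdots+\xi_hy_h)\in\KK(u)[\xi].
\]
By the previous paragraph, $P$ vanishes whenever every $\xi_l$ is a subset sum of
$\tau_1,\ldots,\tau_m$. These points form a grid of side $2^m$, and $P$ has degree less than
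$2^m$. So $P=0$.

Thus $H(u+\zeta)$ is orthogonal to every vector that is orthogonal to $S_i$. It therefore lies in
the span of $S_i$ over $\KK(u,\xi)$.
\end{proof}

The two parameters play separate roles. The number $m$ of available steps depends on the degree,
but only logarithmically, since each new $\tau_b$ doubles the number of subset sums. The number
of steps actually taken depends only on $s$.

\subsection{Eliminating the Directions}\label{subsec-elim}

Define $\rho(s,0)=0$ and $\kappa(s,0)=1$, and for $N\ge1$ put
\[
\rho(s,N)=s+\rho(s!,N-1),\qquad \kappa(s,N)=s\cdot\kappa(s!,N-1).
\]

\begin{theorem}\label{thm-cyl}
Let $\Gamma:\KK^t\to\KK^R$ be a linear map such that $\pi_j\Gamma$ is invertible for every
$j\in[N]$. Let $F\ne0$ be a sum of at most $s$ cylinder terms over $\pi_1,\ldots,\pi_N$, each of
degree at most $D$. Suppose that $2^m>\kappa(s,N)\,D$. Then there is $z\in B_{\rho(s,N)}$ such that
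$F(\Gamma\theta+z)$ is a nonzero polynomial in $\theta=(\theta_1,\ldots,\theta_t)$.
\end{theorem}

\begin{proof}
We use induction on $N$, for all $s$ and $D$ at once. If $N=0$, then $F$ is a nonzero constant and
we take $z=0$.

Let $N\ge1$, $\pi=\pi_N$ and $K=\ker\pi$. Write
\[
F(u)=\sum_{i=1}^sg_i(\pi u)\,H_i(u),
\]
where each $H_i$ is a nonzero cylinder term over $\pi_1,\ldots,\pi_{N-1}$ of degree at most $D$.
(For a zero or missing term, take $g_i=0$ and $H_i=1$.) Put $H=(H_1,\ldots,H_s)$.

Choose $z_1,\ldots,z_r\in B_{s-1}\cap K$ such that the vectors $H(u+z_l)$ form a basis of the span
over $\KK(u)$ of all $H(u+z)$ with $z\in B_{s-1}\cap K$. Here $1\le r\le s$. Choose a set
$J\subseteq[s]$ of $r$ coordinates such that
\[
W(u):=\det\big(H_i(u+z_l)\big)_{i\in J,\;l\in[r]}\ne0 .
\]
Since $D<2^m$, Lemma~\ref{lem-span} expresses $H(u+\zeta)$ as a linear combination of
$H(u+z_1),\ldots,H(u+z_r)$. By Cramer's rule on the coordinates in $J$, the coefficients have the
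form $A_l/W$ with $A_l\in\KK[u,\xi]$. So
\[
W(u)\,H(u+\zeta)=\sum_{l=1}^rA_l(u,\xi)\,H(u+z_l).
\]
Take the inner product of both sides with $(g_1(\pi u),\ldots,g_s(\pi u))$. Since
$\pi(u+\zeta)=\pi(u+z_l)=\pi u$, we obtain the polynomial identity
\begin{equation}\label{eqn-key}
W(u)\,F(u+\zeta)=\sum_{l=1}^rA_l(u,\xi)\,F(u+z_l).
\end{equation}

Expanding the determinant writes $W$ as a sum of $r!\le s!$ cylinder terms over
$\pi_1,\ldots,\pi_{N-1}$, each of degree at most $sD$. We have $2^m>\kappa(s!,N-1)\cdot sD$. So by
induction there is $z'\in B_{\rho(s!,N-1)}$ with $W(\Gamma\theta+z')\ne0$.

As $\pi\Gamma$ is invertible, $\KK^R$ is the direct sum of $K$ and the image of $\Gamma$. Hence
$(\theta,\xi)\mapsto\Gamma\theta+z'+\zeta$ is an invertible affine change of variables, and
$F(\Gamma\theta+z'+\zeta)\ne0$.

Now substitute $u=\Gamma\theta+z'$ in (\ref{eqn-key}). The left side is a product of two nonzero
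polynomials in $\KK[\theta,\xi]$. Therefore $F(\Gamma\theta+z'+z_l)\ne0$ for some $l$. The vector
$z=z'+z_l$ lies in $B_{\rho(s,N)}$.
\end{proof}

\subsection{Reducing the Variables}\label{subsec-reduce}

The next lemma says that a circuit stays nonzero under any substitution that respects one small
space of forms. A \emph{linear substitution} $\psi$ replaces each variable by a linear form, or by
zero, in some new variables.

\begin{lemma}\label{lem-cert}
Let $\KK$ be algebraically closed. Let $T_1,\ldots,T_k\in\KK[x_0,\ldots,x_n]$ be products of $D$
nonzero linear forms each, and let $L$ be the set of these forms. There is a space $U$, spanned by
at most $k-1$ forms of $L$, with the following property.

Let $\psi$ be a linear substitution that is injective on $U+\KK\ell$ for every $\ell\in L$. Then
$\sum_i\alpha_iT_i\ne0$ implies $\sum_i\alpha_i\psi(T_i)\ne0$, for all
$\alpha_1,\ldots,\alpha_k\in\KK$.
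\end{lemma}

\begin{proof}
Put $\phi_i=T_i/T_1$, and let $r\le k-1$ be the transcendence degree of $\phi_2,\ldots,\phi_k$ over
$\KK$. If $r=0$, the $T_i$ are scalar multiples of $T_1$. Then $U=0$ works, because $\psi$ kills no
form of $L$. So assume $r\ge1$.

\medskip\noindent\emph{Step 1: a general subspace.} We claim that there is a subspace
$\Lambda\subseteq\KK^{n+1}$ of dimension $r+1$ such that
\begin{enumerate}
\item[(i)] every set of at most $r+1$ forms of $L$ keeps its rank when restricted to $\Lambda$, and
\item[(ii)] the restrictions of the $\phi_i$ to $\Lambda$ have transcendence degree $r$.
\end{enumerate}

Let $O\subset\PP^n$ be the open set on which no form of $L$ vanishes. The image of
$\phi=(\phi_2,\ldots,\phi_k):O\to\KK^{k-1}$ has dimension $r$. Let $I$ be the irreducible variety of
pairs $(p,\Lambda)$ with $\dim\Lambda=r+1$ and $p\in O\cap\PP(\Lambda)$. Condition (i) defines a
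nonempty open subset of $I$.

Consider also the pairs for which $p$ is an isolated point of $\PP(\Lambda)\cap\phi^{-1}(\phi(p))$.
They form an open subset of $I$, by upper semicontinuity of fiber dimension for the map
$(p,\Lambda)\mapsto(\phi(p),\Lambda)$. This subset is nonempty. Indeed, the fiber of $\phi$ through
a general $p$ has dimension $n-r$, and we may cut it by $n-r$ general hyperplanes through $p$.

Take a pair in both open subsets. The restriction of $\phi$ to the $r$-dimensional variety
$O\cap\PP(\Lambda)$ has a fiber with an isolated point. So its image has dimension $r$, which is
(ii).

\medskip\noindent\emph{Step 2: a flag.} Choose $r$ of the $\phi_i$ that are algebraically
independent on $\Lambda$, and assign them real values that are linearly independent over $\QQ$.
This defines a valuation on the field they generate, trivial on $\KK$. Extend it to a real
valuation $v$ of the field of rational functions on $\Lambda$.

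For every real $\gamma$, the linear forms on $\Lambda$ with $v\ge\gamma$, together with $0$, form a
subspace. These subspaces are nested. So there is a complete flag
$0=E_0\subset E_1\subset\cdots\subset E_{r+1}$ of spaces of linear forms on $\Lambda$ such that $v$
takes a constant value $\gamma_b$ on $E_b\setminus E_{b-1}$.

Let $m_{i,b}$ be the number of factors of $T_i$, counted with multiplicity, whose restrictions lie
in $E_b$. Put $A_{i,b}=m_{i,b}-m_{1,b}$. As every $T_i$ has $D$ factors,
\[
v(\phi_i)=\sum_{b=1}^r(\gamma_b-\gamma_{b+1})\,A_{i,b}.
\]
Among these values, $r$ are linearly independent over $\QQ$. Hence the integer matrix
$A=(A_{i,b})$, which has $r$ columns, has rank $r$.

In particular, the first column of $A$ is nonzero and consecutive columns differ. So for every
$b\in[r]$, some $\ell_b\in L$ restricts to an element of $E_b\setminus E_{b-1}$. Let $U_b$ be the
span of $\ell_1,\ldots,\ell_b$, and let $U=U_r$. By (i), a form of $L$ restricts into $E_b$ if and
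only if it lies in $U_b$. Thus $m_{i,b}$ is the number of factors of $T_i$ in $U_b$.

\medskip\noindent\emph{Step 3: the substitution.} Let $\psi$ be as in the statement. The forms
$y_b=\psi(\ell_b)$, for $b\in[r]$, are linearly independent. Extend them to a basis of the linear
forms in the new variables. Choose reals $\omega_1>\cdots>\omega_r>0$ that are linearly independent
over $\QQ$, and set $\omega_{r+1}=0$. Give $y_b$ the weight $\omega_b$, and give the other basis
elements the weight $0$. Let $v'$ be the valuation that assigns to a polynomial the least weight of
its monomials in this basis.

If $\ell\in U_b\setminus U_{b-1}$, then $v'(\psi(\ell))=\omega_b$. If $\ell\in L\setminus U$, then
$\psi(\ell)$ is not in the span of $y_1,\ldots,y_r$, by the hypothesis on $\psi$. So
$v'(\psi(\ell))=0$. Therefore
\[
v'\big(\psi(T_i)/\psi(T_1)\big)=\sum_{b=1}^r(\omega_b-\omega_{b+1})\,A_{i,b}.
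\]
Since $A$ has rank $r$, some $r$ of these values are linearly independent over $\QQ$. The
corresponding ratios are algebraically independent, because distinct monomials in them have
distinct values.

Hence $\psi$ maps the finitely generated domain $\KK[\phi_2,\ldots,\phi_k]$, of transcendence
degree $r$, onto a domain of transcendence degree at least $r$. A quotient by a nonzero prime ideal
would have smaller transcendence degree, so this map is injective. Apply it to
$\sum_i\alpha_i\phi_i$.
\end{proof}

\subsection{Assembling the Hitting Set}\label{subsec-count}

Both theorems follow from one construction. Let $\FF$ be a field and $\beta$ an indeterminate. Put
\[
\lambda=(1,\beta,\ldots,\beta^n)^{\mathsf T},\qquad
\Gamma=(\beta^{il})_{i\in[R],\,l\in[t]},\qquad \tau_b=\beta^b .
\]
The subset sums of the $\tau_b$ are distinct, in every characteristic.

\begin{definition}{\bf[Frames]}
Let $\calL\subseteq\FF^{n+1}$ be a set of linear forms in $x_0,\ldots,x_n$ that contains $x_0$. A
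\emph{$k$-frame} for $\calL$ consists of a finite family $\calM$ of $(n+1)\times R$ matrices over
$\FF$, surjective linear maps $\pi_1,\ldots,\pi_N:\FF^R\to\FF^t$, and a finite set
$\calV\subset\FF^R$, such that the following hold.
\begin{enumerate}
\item[(F1)] If $U$ is spanned by at most $k-1$ forms of $\calL$, then $\ell\mapsto\ell M$ is
injective on $U$ for some $M\in\calM$.
\item[(F2)] For all $\ell\in\calL$ and $M\in\calM$, the function $u\mapsto\ell Mu$ factors through
some $\pi_j$.
\item[(F3)] Every $\ker\pi_j$ is spanned by vectors from $\calV$, and every $\pi_j\Gamma$ is
invertible over $\FF(\beta)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem-frame}
Suppose we are given a $k$-frame for $\calL$. Consider the $\sps(k,d,n)$ circuits over $\FF$ whose
nonzero factors $\ell_{i,j}$, homogenized with $x_0$, lie in $\calL$. These circuits have an explicit
hitting set of size at most
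\[
g\cdot|\calM|\cdot n\,d^{\,t+2},
\]
where $g$ is a computable function of $k$, $N$, $R$ and $|\calV|$.
\end{lemma}

\begin{proof}
Put $D=d+1$, $\rho=\rho(k,N)$ and $\kappa=\kappa(k,N)$. Let $m$ be the least integer with
$2^m>\kappa D$, and let $e=\max(n,m,Rt)$. For $M\in\calM$ and $z\in B_\rho$, define
\[
p_{M,z}(\beta,\theta)=\lambda+M(\Gamma\theta+z)\in\FF[\beta,\theta_1,\ldots,\theta_t]^{n+1}.
\]
Its coordinates have degree at most $e$ in $\beta$ and at most $1$ in $\theta$.

Fix sets $G'\subseteq G$ of sizes $D+1$ and $De+1$ in $\FF$, or in an extension if $\FF$ is too
small. Evaluate every $p_{M,z}$ at all points of $G\times(G')^t$. For each resulting vector
$(p_0,\ldots,p_n)$ with $p_0\ne0$, put $(p_1/p_0,\ldots,p_n/p_0)$ in the hitting set.

\medskip\noindent\emph{Correctness.} Let $C$ be a nonzero circuit of the class, with its zero terms
removed. Put
\[
\widehat C=x_0^D\,C(x_1/x_0,\ldots,x_n/x_0)=\sum_i\alpha_iT_i .
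\]
There are at most $k$ terms, and each $T_i$ is a product of $D$ forms from $\calL$. Since $D>d$, the
variable $x_0$ divides $\widehat C$. So if $\widehat C(p)\ne0$, then $p_0\ne0$ and
$C(p_1/p_0,\ldots,p_n/p_0)\ne0$.

Let $\KK$ be the algebraic closure of $\FF(\beta)$, and let $U$ be the space given by
Lemma~\ref{lem-cert}. Choose $M$ as in (F1) for the forms that span $U$. Let $\psi$ be the
substitution $x=\lambda u_0+Mu$, so that
\[
\psi(\ell)=(\ell\lambda)\,u_0+(\ell M)\,u .
\]

We check that $\psi$ is injective on $U+\KK\ell$ for every factor $\ell$ of $\widehat C$. This space
and the matrix $M$ are defined over $\FF$, and $M$ is injective on $U$. So the kernel of $M$ on
$U+\KK\ell$ is either zero or spanned by one nonzero vector $a\in\FF^{n+1}$. In the second case
$a\lambda=\sum_ja_j\beta^j\ne0$, so $\psi(a)\ne0$. This proves the injectivity.

By Lemma~\ref{lem-cert}, $\psi(\widehat C)\ne0$. This polynomial is homogeneous, so it stays nonzero
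when we set $u_0=1$. Thus
\[
F(u):=\widehat C(\lambda+Mu)\ne0 .
\]
By (F2), each factor $\ell\lambda+\ell Mu$ is a polynomial in some $\pi_ju$. So $F$ is a sum of at
most $k$ cylinder terms of degree at most $D$. By (F3), Theorem~\ref{thm-cyl} applies. It gives
$z\in B_\rho$ with
\[
\widehat C\big(p_{M,z}(\beta,\theta)\big)=F(\Gamma\theta+z)\ne0 .
\]
This is a polynomial in $\FF[\beta,\theta]$, of degree at most $De$ in $\beta$ and at most $D$ in
each $\theta_l$. It is therefore nonzero at some point of $G\times(G')^t$.

\medskip\noindent\emph{Size.} The number of points is at most
\[
|\calM|\,(1+m|\calV|)^\rho\,(De+1)(D+1)^t .
\]
We have $e\le nmRt$, $t\le R$ and $D\le2d$. So this is at most $|\calM|\,n\,d^{\,t+1}m^{\rho+1}$
times a function of $\rho$, $R$ and $|\calV|$. Finally, the inequality $y\le2\cdot2^y$ with
$y=m/(\rho+1)$ gives
\[
m^{\rho+1}\le(2\rho+2)^{\rho+1}\,2^m\le(2\rho+2)^{\rho+1}\cdot2\kappa D .
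\]
The bound follows.
\end{proof}

\subsection{Finite Fields: Proof of Theorem~\ref{thm-main}}\label{subsec-main}

Let $\calL$ be the set of all linear forms over $\FF_q$. We build a $k$-frame with $R=k$ and $t=1$.

Let $\pi_1,\ldots,\pi_N$ be the nonzero linear functionals on $\FF_q^k$, one from each class of
scalar multiples, so that $N<q^k$. Let $\calV=\FF_q^k$. Then (F2) holds for every matrix $M$ over
$\FF_q$. Condition (F3) holds because $\pi_j\Gamma$ is a nonzero polynomial in $\beta$.

For (F1) we adapt the powering construction of small-bias spaces~\cite{AGHP92}. Let $Q$ be the least
power of $q$ with $Q>nq^k$. Fix an $\FF_q$-linear surjection $\chi:\FF_Q\to\FF_q^k$. For
$\alpha,\eta\in\FF_Q$, let $M_{\alpha,\eta}$ be the matrix with rows $\chi(\eta\alpha^j)$ for
$j=0,\ldots,n$. Let $\calM$ be the family of all these matrices. Then
$|\calM|\le Q^2\le n^2q^{2k+2}$, and
\[
aM_{\alpha,\eta}=\chi\Big(\eta\sum_{j=0}^na_j\alpha^j\Big)\qquad\text{for }a\in\FF_q^{n+1}.
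\]

Let $U\subseteq\FF_q^{n+1}$ have dimension at most $k-1$. It has fewer than $q^k$ nonzero vectors
$a$, and each polynomial $\sum_ja_jy^j$ has at most $n$ roots. So some $\alpha\in\FF_Q$ is a root of
none of them. For this $\alpha$ and each nonzero $a\in U$, exactly a $q^{-k}$ fraction of all $\eta$
satisfy $aM_{\alpha,\eta}=0$. Hence for some $\eta$ the matrix $M_{\alpha,\eta}$ is injective on $U$.

Lemma~\ref{lem-frame} now gives a hitting set of size $f(k,q)\,n^3d^3$. Its construction uses the
field $\FF_Q$ and an extension of $\FF_q$ with more than $De$ and at most $qDe$ elements. Both can be
found by exhaustive search in time $f(k,q)\,\poly(n,d)$, and the points can be listed within the same
bound. This proves Theorem~\ref{thm-main}.

To estimate $f$, put $s_0=k$ and $s_{j+1}=s_j!$. Then $\rho(k,N)=\sum_{j<N}s_j$ and
$\kappa(k,N)=\prod_{j<N}s_j$. Since $s!\le2^{2^s}$, we have $s_j\le\tow(k+2j)$. The function $f$ is
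obtained from $\rho$, $\kappa$ and $q^k$ by a bounded number of products and exponentiations. So
$f(k,q)\le\tow(O(q^k))$. For $k\le\log_q\log^*S-O(1)$ this is at most $S$, which proves
Corollary~\ref{cor-poly}. \qed

\subsection{Sparse Linear Forms: Proof of Theorem~\ref{thm-sparse}}\label{subsec-sparse}

Let $\FF$ be any field and $t=c+1$. Let $\calL$ be the set of linear forms that involve at most $t$
of the variables $x_0,\ldots,x_n$. Put $w=kt$ and $R=w^2$.

Let $\pi_1,\ldots,\pi_N$ be the projections of $\FF^R$ onto its sets of $t$ coordinates. Let $\calV$
be the standard basis. Each $\pi_j\Gamma$ is a Vandermonde matrix in distinct powers of $\beta$, with
its rows scaled by nonzero elements. So (F3) holds.

For $\calM$ we use the hash functions of \cite{FKS84}. Take a prime $P$ with $n<P\le2n$. For
$a\in[P-1]$ and $0\le j\le n$, let
\[
h_a(j)=1+\big((aj\bmod P)\bmod R\big).
\]
Let $M_a$ be the matrix whose $j$th row is the unit vector with index $h_a(j)$, and let $\calM$ be the
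family of these matrices. For $\ell\in\calL$, the vector $\ell M_a$ has at most $t$ nonzero
coordinates. This gives (F2).

If $h_a(j)=h_a(j')$ with $j\ne j'$, then $a(j-j')\equiv\pm lR\pmod P$ for some $1\le l\le(P-1)/R$.
For a given pair $j,j'$, this happens for at most $2(P-1)/R$ values of $a$. Since
$\binom w2\cdot2/R<1$, on any set of at most $w$ indices some $h_a$ is injective. A space $U$ as in
(F1) involves at most $w$ variables, and for such an $a$ the matrix $M_a$ is injective on $U$. This
gives (F1).

We have $|\calM|<2n$, and $N$, $R$ and $|\calV|$ depend only on $k$ and $c$. Lemma~\ref{lem-frame}
gives a hitting set of size $f'(k,c)\,n^2d^{\,c+3}$. \qed

\section{Concluding Remarks}

The tower in $f$ has a single source: each elimination replaces $s$ terms by $s!$ terms. We know of no
example that requires anything like this. Can the radius $\rho$ in Theorem~\ref{thm-cyl} be made
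polynomial in $s$ and $N$? That would make $f$ doubly exponential in $k$. A bound polynomial in $s$
and $\log N$ would give a polynomial time test for top fanin $(\log S)^{\Omega(1)}$ over every fixed
finite field.

The main open case is that of dense linear forms over a large field. There the reduced circuit can
have as many directions as it has factors, and eliminating them one at a time is useless. Rank bounds
say that the forms of a simple and minimal identity lie in a subspace of small dimension. Our proofs
suggest asking for more. Over the complex numbers, do these forms, viewed as points of a projective
space, always lie on a curve whose degree depends only on $k$? The identities of \cite{KS07,SS11} show
that the answer is no over $\FF_2$. In characteristic $0$, such a theorem could take the place of the
finite set of directions used here.

\end{document}
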